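\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Sy}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Lc}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\ep}{\boldsymbol\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\begin{center}
\Large Exponential mixing for three-dimensional power law and Bingham fluids\\ forced on finitely many modes\\[2ex]
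\large Claude. Autonomous unpublished manuscript
\end{center}

\noindent\textbf{Abstract:}
We study an incompressible non-Newtonian fluid on the three-dimensional torus,
$$\mathrm dv=\Div S(\ep(v))\dd t-(\nabla v)v\dd t-\nabla\pi\dd t+f\dd t+\sum_{j=1}^m\sigma_j\dd\beta_j,$$
where the force acts on finitely many Fourier modes. The stress may be given by the power law $S(\ep)=(1+|\ep|)^{p-2}\ep$ with any $p>\frac65$, $p\neq2$, by the degenerate law $|\ep|^{p-2}\ep$ with $p>\frac65$, $p\notin2\N$, or by the Bingham or Herschel--Bulkley law. We construct Markov families of Leray solutions. If the modes $|k|\le5$ are forced, we prove that every such family has exactly one invariant measure. This measure attracts all finite energy data exponentially fast in total variation. There is no condition on the size of the viscosity or of the force. The proof rests on a quantitative H\"ormander condition produced by the singularity of the viscosity at zero shear rate, and on a smoothing property of Leray solutions near regular flows.\\

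\noindent\textbf{Keywords:}
power law fluids, Bingham fluids, Smagorinsky model, degenerate noise, Markov selection, strong Feller property, exponential mixing

\section{Introduction}

On the torus $G=(\R/2\pi\mathbb Z)^3$, the velocity $v$ and the pressure $\pi$ of an incompressible fluid of unit density obey
\begin{equation}\label{eq:det}
\partial_tv+(\nabla v)v+\nabla\pi=\Div S+f,\qquad \Div v=0 .
\end{equation}
In a generalized Newtonian fluid the stress is $S=\nu(|\ep(v)|)\ep(v)$, where $\ep(v)=\frac12(\nabla v+\nabla v^T)$ and $|\ep(v)|$ is the shear rate. Two standard choices are the power law and the Herschel--Bulkley law,
\begin{align}
S(A)&=\bar\nu\,(\kappa+|A|)^{p-2}A, &&\bar\nu>0,\ \kappa\geq0,\label{eq:power}\\
S(A)&=g\frac{A}{|A|}+\bar\nu\,|A|^{p-2}A, &&\bar\nu>0,\ g>0.\label{eq:HB}
\end{align}
For $p=3$, \eqref{eq:power} is the Smagorinsky model of turbulence. For $p=2$, \eqref{eq:HB} describes a Bingham fluid with yield stress $g$.

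Ladyzhenskaya \cite{La} and Lions \cite{Li} constructed weak solutions for $p\ge\frac{11}5$. These are unique if $p\geq\frac52$ and $\kappa>0$. The existence theory was extended to $p>\frac85$ in \cite{Wo} and to $p>\frac65$ in \cite{DRW,BDS}. Fluids with a yield stress are covered by \cite{BGMS}.

In the statistical description of turbulence one stirs the fluid at random on the large scales only. This leads to
\begin{equation}\label{eq:spde}
\mathrm dv=\big(\Div S(\ep(v))-(\nabla v)v-\nabla\pi+f\big)\dd t+\sum_{j=1}^m\sigma_j\dd\beta_j,\qquad\Div v=0,
\end{equation}
with trigonometric polynomials $f,\sigma_j$ and independent Brownian motions $\beta_j$. Martingale solutions for stochastic power law fluids were obtained by Terasawa and Yoshida \cite{TY,Yo} on the torus. Breit \cite{Br} obtained them for \eqref{eq:power} with $\kappa=1$ and $p>\frac85$, in bounded domains and with multiplicative noise. His paper is our starting point. Once solutions exist, the basic question is whether the model selects one statistical steady state, whatever the initial datum.

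Most of what is known about this question concerns Newtonian fluids.
\begin{itemize}
\item In two dimensions, Hairer and Mattingly \cite{HM1,HM2} proved unique ergodicity and exponential mixing in a Wasserstein distance for a finite set of forced modes that does not depend on the viscosity. Their general theory \cite{HM3} applies to semilinear equations with polynomial nonlinearities. Other kinds of degenerate noise are treated in \cite{KNS,LXZ}.
\item In three dimensions one works with Markov selections. They are uniquely ergodic and mixing if the noise acts on all modes \cite{DD,FR,Ro}, or on all but finitely many \cite{RX,ADX}.
\end{itemize}
For shear thickening fluids, Barrera and T\"olle \cite{BT} allow degenerate noise, but need the viscosity to be large compared with it. For $p<\frac65$, Berkemeier \cite{Be} constructs infinitely many ergodic Leray--Hopf solutions by convex integration. We are not aware of any result on unique ergodicity for \eqref{eq:spde} with a shear dependent viscosity of arbitrary size and a fixed finite set of forced modes, even for $p\geq\frac52$.

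Theorem \ref{thm:main} gives such a result for $p>\frac65$, with exponential convergence in total variation. It applies to analytic viscosities with a power singularity at zero shear rate. This includes \eqref{eq:HB}, and it includes \eqref{eq:power} whenever $S$ is not a polynomial. There are three difficulties.

First, the equation is quasilinear and $S$ is not smooth, so the brackets in H\"ormander's condition are not defined at a general state. They are defined at states whose shear rate vanishes nowhere. Such states are generic, since $\ep(v)$ has five components and depends on three variables. By moving such a state in the forced directions we can create a single zero of the shear rate at any prescribed point. High derivatives of the stress concentrate there and read off the strain of a test field at that point. Analytic continuation carries this information back to the original state. The convective term plays no role in this argument.

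Second, the equation has to be linearized along regular solutions, whereas Leray solutions have very little regularity. We show that a Leray solution which is $L^2$-close to a regular state becomes regular after a short time.

Third, without uniqueness two nearby solutions cannot be kept together forever. Their laws have to merge before regularity is lost. We prove that their distance can be halved in time $\tau$ at cost $\exp(\tau^{-4/5})$. As $\frac45<1$, infinitely many halvings fit into a short time interval.

Several tools are borrowed. The regularized integration by parts is that of \cite{HM1}, and the iteration over shrinking time steps is modelled on the method of Lebeau and Robbiano \cite{LR}. Stochastic Taylor expansions were used to bound Malliavin matrices by Kusuoka and Stroock \cite{KS}. We combine them with the Carbery--Wright inequality \cite{CW} and with a net argument of the kind used for random matrices. The passage from regular solutions to Markov selections follows \cite{FR,Ro}.

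Section 2 contains the assumptions and the results. Section 3 treats regular flows and the smoothing of Leray solutions, and Section 4 the H\"ormander condition. In Section 5 we prove the halving estimate by means of a Galerkin system. The main theorems are proved in Section 6. Markov solutions are constructed in the appendix.

\section{Probability framework and main theorems}

Let $H$ be the space of real solenoidal fields in $L^2(G)^3$ with mean zero. Its norm and scalar product are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, and $\mathcal P$ is the orthogonal projection onto $H$. The associated Sobolev spaces $H^s$ carry the norms $\|(-\Delta)^{s/2}\cdot\|$. Let $\Pi_N$ be the projection onto the modes $|k|\le N$, and $H_N=\Pi_NH$. We write $\Sy$ for the five-dimensional space of traceless symmetric $3\times3$ matrices.

Let $S(A)=\nu(|A|)A$ for $A\in\Sy\setminus\{0\}$, and $S(0)=0$. We assume the following.
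\begin{itemize}
\item[(S1)] The function $\nu:(0,\infty)\to(0,\infty)$ is real analytic and $(r\nu(r))'>0$. We put $g=\lim_{r\downarrow0}r\nu(r)\geq0$.
\item[(S2)] There is $p>\frac65$ such that $c\,r^{p-2}\le\nu(r)\le C\,r^{p-2}$ for $r\ge1$.
\item[(S3)] The function $\nu$ extends holomorphically to a half-disc $\{|r|<r_0,\ \operatorname{Re}r>0\}$, in which
$$\nu(r)=\nu_0+\nu_1r^\alpha(1+o(1))\quad\text{as }r\to0.$$
Here $\nu_0\in\R$, $\nu_1\neq0$ and $\alpha\in[-1,\infty)\setminus\{0,2,4,\dots\}$.
\end{itemize}
For $p>\frac65$ these conditions hold for \eqref{eq:power} with $\kappa>0$, $p\ne2$ (then $\alpha=1$), for \eqref{eq:power} with $\kappa=0$, $p\notin2\N$ (then $\alpha=p-2$), and for \eqref{eq:HB} (then $\alpha=-1$).

We call $\Sigma\in\Sy$ a \emph{stress for} $A$ if $A\ne0$ and $\Sigma=S(A)$, or if $A=0$ and $|\Sigma|\le g$. This relation is the subdifferential of a strictly convex function, so it is strictly monotone. It satisfies
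\begin{equation}\label{eq:growth}
|\Sigma|\le C(1+|A|^{p-1}),\qquad \Sigma:A=|\Sigma||A|\ge c|A|^p-C .
\end{equation}
Moreover, $S$ extends holomorphically to a complex neighbourhood of $\Sy\setminus\{0\}$, and $S'(A)$ is positive definite for $A\in\Sy\setminus\{0\}$.

Our assumption on the force is:
\begin{itemize}
\item[(N)] The fields $\sigma_1,\dots,\sigma_m\in H$ are trigonometric polynomials, their span $E$ contains $H_5$, and $f\in E$.
\end{itemize}
We set $W(t)=tf+\sum_j\sigma_j\beta_j(t)$.

\begin{definition}[Leray solution]\label{def:leray}
Let $w\in C([0,\infty);E)$ with $w(0)=0$. A weakly continuous map $v:[0,\infty)\to H$ with $v\in L^p_{\rm loc}([0,\infty);W^{1,p}(G))$ is a \emph{Leray solution driven by $w$} if there is a measurable $\Sigma$, which is a stress for $\ep(v)$ almost everywhere, such that
\begin{enumerate}
\item[(a)] $v(t)=v(0)+\int_0^t\mathcal P\Div(\Sigma-v\otimes v)\dd t'+w(t)$ in $H^{-3}$ for all $t\ge0$;
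\item[(b)] for $s=0$ and for almost every $s>0$, and for all $t\geq s$,
\begin{equation}\label{eq:energy}
\tfrac12\|v-w\|^2\Big|_s^t+\int_s^t\!\!\int_G\Sigma:\ep(v)\le\int_s^t\!\!\int_G(\Sigma-v\otimes v):\nabla w .
\end{equation}
\end{enumerate}
The times $s$ for which (b) holds are called \emph{admissible}.
\end{definition}

By (a), inequality \eqref{eq:energy} does not change if a constant element of $E$ is added to $w$. Suppose that $\|w\|\le b$ on $[s,t]$. Distinguishing the cases $|\ep(v)|\geq2|\nabla w|$ and $|\ep(v)|<2|\nabla w|$, we find $\Sigma:\nabla w\le\frac12\Sigma:\ep(v)+C_b\|w\|$. Hence
\begin{equation}\label{eq:apriori}
\|v-w\|^2\Big|_s^t+\int_s^t\!\!\int_G\Sigma:\ep(v)\le C_b\int_s^t\|w\|\big(1+\|v-w\|^2\big).
\end{equation}

\begin{definition}[Markov solution]\label{def:markov}
A \emph{martingale solution} starting at $v_0\in H$ consists of a filtered probability space, an $m$-dimensional Brownian motion $\beta$ for this filtration, and an adapted process $v$ with $v(0)=v_0$ which is almost surely a Leray solution driven by $W$.

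A \emph{Markov solution} is a Borel family $(\mathbf P_{v_0})_{v_0\in H}$ of probability measures on $C([0,\infty);H^{-3})$ such that
\begin{enumerate}
\item[(a)] $\mathbf P_{v_0}$ is the law of a martingale solution starting at $v_0$;
\item[(b)] for each $v_0$ there is a Lebesgue null set $\mathcal T(v_0)$ such that, for $s\notin\mathcal T(v_0)$, the conditional law under $\mathbf P_{v_0}$ of $v(s+\cdot)$ given $v|_{[0,s]}$ is $\mathbf P_{v(s)}$.
\end{enumerate}
\end{definition}

Condition (b) is the almost sure Markov property of \cite{FR}. Let $P_t(v_0,\cdot)$ be the law of $v(t)$ under $\mathbf P_{v_0}$. Then
\begin{equation}\label{eq:CK}
P_{s+t}(v_0,\cdot)=\int_HP_s(v_0,\mathrm dv_1)P_t(v_1,\cdot)\qquad\text{for }s\notin\mathcal T(v_0),\ t\geq0 .
\end{equation}
A probability measure $\mu$ on $H$ is \emph{invariant} if $\mu P_t=\mu$ for all $t\geq0$. We write $\|\mu-\mu'\|_\TV=\sup_B|\mu(B)-\mu'(B)|$.

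\begin{theorem}[Mixing]\label{thm:main}
Assume {\rm(S1)--(S3)} and {\rm(N)}. Then Markov solutions exist. Every Markov solution has exactly one invariant probability measure $\mu$, and
$$\|P_t(v_0,\cdot)-\mu\|_\TV\le C\,e^{\|v_0\|}\,e^{-ct}\qquad\text{for all }v_0\in H,\ t\ge0 .$$
The constants $c,C>0$ do not depend on the Markov solution.
\end{theorem}

The main step is a strong Feller property at the points of
$$\Oc=\{u\in H^4:\ \ep(u)(x)\neq0\text{ for all }x\in G\}.$$
This set is open in $H^4$, and it is dense by Lemma \ref{lem:position}.

\begin{theorem}[Continuity in total variation]\label{thm:feller}
Assume {\rm(S1)--(S3)} and {\rm(N)}, and let $u_0\in\Oc$ and $t_0>0$. Then, uniformly over all Markov solutions,
$$\sup_{t\geq t_0}\|P_t(v_0,\cdot)-P_t(u_0,\cdot)\|_\TV\longrightarrow0\qquad\text{as }v_0\to u_0\text{ in }H .$$
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item The same modes work for every constitutive law and for every size of the viscosity, of $f$ and of the noise. We have not tried to minimize the number $5$.
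\item For \eqref{eq:power} with $\kappa>0$ and $p\geq\frac52$, in particular for the Smagorinsky model, solutions are unique. Theorem \ref{thm:main} is then a statement about the usual transition semigroup. In general we do not claim that different Markov solutions have the same invariant measure.
\item Laws which are smooth at $A=0$, such as the Newtonian one, are excluded by (S3). The proof also uses the periodic setting, the additive form of the noise, and the fact that the dimension is larger than two.
\end{itemize}
\end{remark}

Below, $K$ is a positive integer. Constants $c,C$ may depend on $\nu$, $f$, the $\sigma_j$ and $K$.

\section{Flows with non-vanishing shear rate}

For $y\in\R^3$ let $u(\cdot+iy)$ be the field with Fourier coefficients $e^{-k\cdot y}\hat u_k$. For $r\geq0$ put
$$\|u\|_{(r)}=\sup_{|y|\le r}\|u(\cdot+iy)\|_{H^4},\qquad \Oc^r_K=\big\{u\in H:\ \|u\|_{(r)}\le K,\ |\ep(u)|\ge1/K\text{ on }G\big\},$$
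and $\Oc_K=\Oc_K^0$. These sets are compact in $H$ and in $C^2(G)$, and $\Oc=\bigcup_K\Oc_K$. By interpolation there is $c_K>0$ such that
\begin{equation}\label{eq:interp}
u\in\Oc_K,\quad\|u'\|_{H^4}\le2K,\quad\|u-u'\|\le c_K\quad\Longrightarrow\quad|\ep(u')|>\tfrac1{2K}\text{ on }G.
\end{equation}
On $\Oc$ we define $F(u)=\mathcal P\Div\big(S(\ep(u))-u\otimes u\big)$. Monotonicity of $S$ gives
\begin{equation}\label{eq:mono}
\langle F(u')-F(u),u'-u\rangle\le\|\nabla u\|_\infty\|u'-u\|^2 .
\end{equation}

\begin{lemma}\label{lem:local}
There is a nonincreasing sequence $\delta_K\in(0,1)$ with the following property. Let $r,T\in[0,\delta_K]$ and $a\in\Oc_K^r$, and let $w\in C([0,T];E)$ satisfy $\sup\|w\|\le\delta_K$.
\begin{enumerate}
\item[a)] For $R\geq1/\delta_K$ the Galerkin equation
\begin{equation}\label{eq:galerkin}
u^R(t)=\Pi_Ra+\int_0^t\Pi_RF(u^R)\dd t'+w(t)
\end{equation}
has a solution on $[0,T]$, and $u^R(t)\in H_R\cap\Oc^{r+t}_{2K}$.
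\item[b)] As $R\to\infty$, $u^R$ converges in $C([0,T];H)$ to a solution of $u(t)=a+\int_0^tF(u)\dd t'+w(t)$. We have $u(t)\in\Oc_{2K}^{r+t}$, $\|u(t)-u^R(t)\|\le Ce^{-rR}$, and
\begin{equation}\label{eq:increments}
\|u(t)-w(t)\|_{H^4}^2\le\|a\|_{H^4}^2+Ct,\qquad\|u(t)-w(t)-a\|\le Ct .
\end{equation}
\end{enumerate}
\end{lemma}

We call $u$ the \emph{regular solution}. By \eqref{eq:mono} it is unique, and it is Lipschitz continuous in $a\in\Oc_K$ for the norm of $H$.

\begin{proof}
We use complex translations as in \cite{GK}. Let $\delta_K$ be so small that $E\subset H_R$. Consider \eqref{eq:galerkin} up to the first time at which $\|u^R(t)\|_{(r+t)}=2K$ or $\min|\ep(u^R(t))|=\frac1{2K}$. For $\theta\in\R^3$ with $|\theta|\le1$, let $U$ and $V$ be the translates of $u^R(t)$ and $u^R(t)-w(t)$ by $i(r+t)\theta$. Since $H^4\subset C^2$, we have $|\ep(U)-\ep(u^R)|\le C\delta_K$. So for small $\delta_K$ the values of $\ep(U)$ lie in a fixed compact set near which $S$ is holomorphic and satisfies $\operatorname{Re}(S'B:\bar B)\geq c|B|^2$. The translation therefore commutes with $\Pi_RF$, and
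$$\partial_tV=i\theta\cdot\nabla V+\Pi_RF(U).$$
By the chain rule, $\Delta^2S(\ep(U))$ equals $S'(\ep(U))\ep(\Delta^2V)$ plus terms bounded in $L^2$. Here we use that $\nabla\ep(U)$, $\nabla^2\ep(U)$ and $\nabla^3\ep(U)$ are bounded in $L^\infty$, $L^4$ and $L^2$ respectively. Also $\|U\otimes U\|_{H^4}\le C$. Hence
$$\frac{\mathrm d}{\mathrm dt}\|V\|_{H^4}^2\le-c\|V\|_{H^5}^2+C\|V\|_{H^5}\le C .$$
Moreover $\|F(U)\|_{H^2}\le C$, so $\|u^R(t)-a\|\le C\delta_K$. For small $\delta_K$ these two bounds and \eqref{eq:interp} show that the stopping time is not reached. This proves a), and $\theta=0$ gives the Galerkin version of \eqref{eq:increments}.

The bound on $F(U)$ shows that the Fourier coefficients of $F(u^R)$ are at most $C|k|^{-2}e^{-r|k|}$. Thus $\|(1-\Pi_R)F(u^R)\|\le CR^{-1/2}e^{-rR}$. By \eqref{eq:mono} and Gronwall's lemma, $\|u^{R'}-u^R\|\le CR^{-1/2}e^{-rR}$ for $R'>R$. Part b) follows.
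\end{proof}

\begin{lemma}\label{lem:relative}
Let $v$ be a Leray solution driven by $w$, let $s$ be admissible, and let $s<T\le s+1$. Let $u:[s,T]\to\Oc_K$ solve $\partial_t(u-w)=F(u)$. Put $z=v-u$ and $D=\int_G(\Sigma-S(\ep(u))):\ep(z)\geq0$. Then
\begin{equation}\label{eq:relative}
\sup_{[s,T]}\|z\|^2+\int_s^TD\dd t\le C\|z(s)\|^2,
\end{equation}
and at almost every time we have, for all $N\geq1$,
\begin{equation}\label{eq:tail}
\|(1-\Pi_N)z\|\le C\big(N^{-1}D^{1/2}+D^{5/6}\big).
\end{equation}
\end{lemma}

\begin{proof}
The field $u-w\in W^{1,\infty}(s,T;H^2)\cap L^\infty(s,T;H^4)$ is an admissible test function in the equation for $v-w$. Expanding $\|(v-w)-(u-w)\|^2$ and using \eqref{eq:energy}, we get
$$\tfrac12\|z\|^2\Big|_s^t+\int_s^tD\le-\int_s^t\!\!\int_Gz\otimes z:\nabla u .$$
This gives \eqref{eq:relative}. Next let $1/K\le|A|\le C$ and let $\Sigma$ be a stress for $A+B$. Then
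$$(\Sigma-S(A)):B\geq c\min\{|B|^2,|B|^{6/5}\}.$$
For small $B$ this follows from $S'(A)>0$. For $B$ in a bounded set it then follows from monotonicity along rays, and for large $B$ from \eqref{eq:growth}. So $\ep(z)=B_1+B_2$ with $\|B_1\|_{L^2}^2+\|B_2\|_{L^{6/5}}^{6/5}\le CD$. Since $z=2\Delta^{-1}\Div\ep(z)$ and $L^{6/5}\subset W^{-1,2}$, we obtain \eqref{eq:tail}.
\end{proof}

In particular, a Leray solution starting in $\Oc$ coincides with the regular solution. The next result shows that it is enough to start near $\Oc$ in $L^2$ in order to become regular.

\begin{proposition}\label{prop:smoothing}
Let $u_0\in\Oc_K$ and $0<t_1\le\delta_{2K}$. There is $e_0>0$ with the following property. If $v$ is a Leray solution driven by $w$ with $\|v(0)-u_0\|\le e_0$, if $t\in[t_1,\delta_{2K}]$, and if $\sup_{[0,t]}\|w\|\le\delta_{2K}$, then $v(t)\in\Oc_{4K}$.
\end{proposition}

\begin{proof}
Put $e_{j+1}=e_j^{33/32}$, and note that $\sum_je_j^{1/8}\to0$ as $e_0\to0$. Starting from $s_0=0$ and $a_0=u_0$, we construct admissible times $s_j<t_1$ and fields $a_j\in\Oc_{2K}$ with
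$$\|v(s_j)-w(s_j)-a_j\|\le e_j .$$
Given $s_j$ and $a_j$, let $u_j$ be the regular solution on $[s_j,t]$ with $u_j(s_j)=a_j+w(s_j)$. It takes values in $\Oc_{4K}$. Put $z_j=v-u_j$. By \eqref{eq:relative} we have $\|z_j\|\le Ce_j$, and there is an admissible time $s_{j+1}\in(s_j,s_j+e_j^{1/8})$ at which \eqref{eq:tail} holds and $D\le Ce_j^{15/8}$. With $N=e_j^{-1/8}$ we define
$$a_{j+1}=(u_j-w+\Pi_Nz_j)(s_{j+1}).$$
If $e_0$ is small, \eqref{eq:tail} gives
$$\|v(s_{j+1})-w(s_{j+1})-a_{j+1}\|\le C\big(e_j^{17/16}+e_j^{25/16}\big)\le e_{j+1}.$$
Since $\|\Pi_Nz_j\|_{H^4}\le Ce_j^{1/2}$, we infer from \eqref{eq:increments} that
$$\|a_{j+1}\|_{H^4}^2\le\|a_j\|_{H^4}^2+Ce_j^{1/8},\qquad\|a_{j+1}-a_j\|\le Ce_j^{1/8}.$$
We sum these bounds over the previous steps and use \eqref{eq:interp}. For small $e_0$ we find $a_{j+1}\in\Oc_{2K}$ and $s_{j+1}<t_1$, so the construction continues. Finally $\|v(t)-u_j(t)\|\le Ce_j\to0$, and $\Oc_{4K}$ is closed in $H$.
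\end{proof}

\section{A H\"ormander condition from the viscous stress}

\begin{lemma}\label{lem:position}
Let $u\in H^4$.
\begin{enumerate}
\item[a)] For $x\neq y$ in $G$, the map $\xi\mapsto(\ep(\xi)(x),\nabla\ep(\xi)(x),\ep(\xi)(y))$ sends $E$ onto $\Sy\times\operatorname{Hom}(\R^3,\Sy)\times\Sy$.
\item[b)] The open set $\mathcal U=\{\xi\in E:u+\xi\in\Oc\}$ has full measure in $E$. Any two of its points are joined by a polygonal path in $\mathcal U$.
\item[c)] Let $x\in G$ and $L\in\operatorname{Hom}(\R^3,\Sy)$. There is $\xi\in E$ such that $A=\ep(u+\xi)$ vanishes at $x$ and nowhere else, and $\nabla A(x)=L$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Choose $i$ with $x_i\neq y_i$. For vector polynomials $Q$ of degree at most three consider
$$\xi(z)=\curl\big[(1-\cos(z_i-y_i))^2\,Q\big(\sin(z_1-x_1),\sin(z_2-x_2),\sin(z_3-x_3)\big)\big].$$
Then $\xi\in H_5$, and $\ep(\xi)$ and $\nabla\ep(\xi)$ vanish at $y$. The $3$-jet of the potential at $x$ is arbitrary. Every affine $\Sy$-valued field is the symmetric gradient of a polynomial field of degree at most two. That field is solenoidal, hence the curl of a cubic one. So $(\ep(\xi)(x),\nabla\ep(\xi)(x))$ is arbitrary. Now exchange the roles of $x$ and $y$.

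b) By a), the set $\{(y,\xi):\ep(u+\xi)(y)=0\}$ is a $C^1$-submanifold of $G\times E$ of dimension $\dim E-2$. Its projection is $E\setminus\mathcal U$. This projection is a null set, and so is the union of the lines which join it to a given point of $\mathcal U$. Hence two points of $\mathcal U$ can both be joined to almost every third point by segments in $\mathcal U$.

c) By a), the fields $\xi$ with $A(x)=0$ and $\nabla A(x)=L$ form a non-empty affine space, on which $\xi\mapsto\ep(\xi)(y)$ is onto for each $y\neq x$. The dimension count of b) shows that almost every element of this space will do.
\end{proof}

\begin{proposition}\label{prop:brackets}
For every $K$ the following holds for all sufficiently large $N$. Let $u\in\Oc_K$, and let $\rho\in H$ be smooth with $\|\ep(\rho)\|=1$ and $\|\nabla\ep(\rho)\|\le N$. Then there are $1\le n\le N^{4/3}$ and $j_1,\dots,j_n$ such that
$$\big|\big\langle F^{(n)}(u)[\sigma_{j_1},\dots,\sigma_{j_n}],\rho\big\rangle\big|\geq\exp(-N^{4/3}).$$
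\end{proposition}

\begin{proof}
Suppose that the claim fails for $u_N,\rho_N$ along a sequence $N\to\infty$. We may assume that $u_N\to u_\infty\in\Oc_K$ in $C^2$. Fix an integer $l>\alpha+5$ and put
$$s_N=N^{-21/20},\qquad\omega_N(y)=s_N^{\,l-\alpha-4}(s_N+|y|)^{\alpha+1-l}.$$

\textbf{Step 1: choice of a point.}
Let $g_N(x)=\int_G\omega_N(y)|\ep(\rho_N)(x+y)-\ep(\rho_N)(x)|\dd y$. Since $\int\omega_N|y|\dd y\le Cs_N$, we have $\|g_N\|_{L^2}\le CN^{-1/20}$. Comparing $L^2$-norms, we find points $x_N$ with
\begin{equation}\label{eq:point}
|\ep(\rho_N)(x_N)|\geq\tfrac12|G|^{-1/2}+N^{1/40}g_N(x_N).
\end{equation}
Along a subsequence, $x_N\to x_\infty$, and the direction of $\ep(\rho_N)(x_N)$ converges to some $B_0\in\Sy$ with $|B_0|=1$.

Let $L$ be an isometry from $\R^3$ into the orthogonal complement of $B_0$ in $\Sy$. Take $\xi_\infty$ from Lemma \ref{lem:position} c) for $u_\infty$, $x_\infty$ and $L$. By part a) of that lemma there are $\xi_N\to\xi_\infty$ and $\eta$ in $E$ such that
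$$A_N=\ep(u_N+\xi_N),\qquad B=\ep(\eta)$$
satisfy $A_N(x_N)=0$ and $B(x_\infty)=B_0$. The $A_N$ converge in $C^1$. So there are $r_1,s_0>0$ such that, for large $N$, we have $|A_N(x)|\geq c|x-x_N|$ on $G$ and
\begin{equation}\label{eq:angle}
|B|\geq\tfrac12,\qquad|A_N:B|\le\tfrac1{10}|A_N||B|,\qquad|A_N|+2s_0|B|<r_0\qquad\text{for }|x-x_N|\le r_1 .
\end{equation}

\textbf{Step 2: holomorphic extension to a sector.}
Let $s$ lie in the sector $\mathcal Z=\{0<|s|<2s_0,\ |\arg s|<2\pi/5\}$, and let $|x-x_N|\le r_1$. We factor the complex bilinear square as
$$q:=(A_N+sB):(A_N+sB)=\big(s|B|+e^{i\phi}|A_N|\big)\big(s|B|+e^{-i\phi}|A_N|\big),$$
where $\phi\in(0,\pi)$ and $|\cos\phi|\le\frac1{10}$. Then $\phi+2\pi/5\le0.94\,\pi$. So each factor has modulus at least $c(|s|+|A_N|)$, and $|\arg q|<\pi$. Thus $\sqrt q$ lies in the half-disc of (S3). It follows that $S(A_N+sB)=\nu(\sqrt q)(A_N+sB)$ is holomorphic in $s\in\mathcal Z$, and it is uniformly bounded because $\alpha\geq-1$. For $|x-x_N|>r_1$ the same holds after decreasing $s_0$, since $|A_N|\geq c$ there. For real $s\in(0,2s_0)$ we have also obtained
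\begin{equation}\label{eq:lower}
|A_N+sB|\geq c(s+|x-x_N|)\quad\text{on }G .
\end{equation}
Define
$$\Psi_N(\xi)=\langle F(u_N)-F(u_N+\xi),\rho_N\rangle,\qquad f_N(s)=\Psi_N(\xi_N+s\eta).$$
Then $f_N(s)$ equals $\int_GS(A_N+sB):\ep(\rho_N)\dd x$ plus a quadratic polynomial in $s$ with bounded coefficients. So $f_N$ extends holomorphically to $\mathcal Z$, with a bound independent of $N$.

\textbf{Step 3: propagation of smallness.}
By \eqref{eq:lower} we have $u_\infty+\xi_\infty+s_0\eta\in\Oc$. Lemma \ref{lem:position} b) gives a polygonal path $\Gamma\subset E$ from $0$ to $\xi_\infty+s_0\eta$ with $u_\infty+\Gamma\subset\Oc$. For large $N$, the functions $\Psi_N$ are holomorphic and uniformly bounded on a fixed complex neighbourhood of $\Gamma$.

We have $\Psi_N(0)=0$. By assumption, all derivatives of $\Psi_N$ at $0$ in the directions $\sigma_j$, up to order $N^{4/3}$, are bounded by $\exp(-N^{4/3})$. Cauchy's estimates control the rest of the Taylor series. Hence $|\Psi_N|\le C\exp(-N^{4/3})$ on a fixed complex ball around $0$. We apply the three circles theorem on complex lines, along a finite chain of balls centred on $\Gamma$. This gives $|\Psi_N|\le C\exp(-cN^{4/3})$ on a fixed complex ball around the end point of $\Gamma$. So $f_N$ satisfies this bound on a fixed arc of the circle $|s|=s_0$ around $s_0$.

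In the domain $\mathcal Z\cap\{|s|<s_0\}$, the harmonic measure of this arc is at least $cs_N^{5/4}$ at all points with $|s-s_N|\le s_N/2$. To see this, map the domain to a half-disc by $s\mapsto s^{5/4}$ and use Hopf's lemma. The two constants theorem and Cauchy's estimate now give
\begin{equation}\label{eq:small}
|f_N^{(l)}(s_N)|\le Cs_N^{-l}\exp\big(-cN^{4/3}s_N^{5/4}\big)=Cs_N^{-l}\exp(-cN^{1/48}).
\end{equation}

\textbf{Step 4: concentration.}
Since $l\geq3$, the polynomial part of $f_N$ drops out, and
\begin{equation}\label{eq:kernel}
s_N^{\,l-\alpha-4}f_N^{(l)}(s_N)=\int_Gk_N:\ep(\rho_N)\dd x,\qquad k_N=s_N^{\,l-\alpha-4}S^{(l)}(A_N+s_NB)[B,\dots,B].
\end{equation}
Put $S_\alpha(Y)=|Y|^\alpha Y$. By (S3) and Cauchy's estimates, $t^{l-1-\alpha}S^{(l)}(tY)\to\nu_1S_\alpha^{(l)}(Y)$ as $t\downarrow0$, locally uniformly in $Y\ne0$. In particular $|S^{(l)}(Y)|\le C|Y|^{\alpha+1-l}$ for bounded $Y$, and \eqref{eq:lower} gives $|k_N(x_N+y)|\le C\omega_N(y)$. We substitute $x=x_N+s_Ny$ and use dominated convergence. Since $|Ly+sB_0|^2=s^2+|y|^2$ and odd terms integrate to zero,
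$$\int_Gk_N\dd x\longrightarrow\nu_1\int_{\R^3}\partial_s^lS_\alpha(Ly+sB_0)\Big|_{s=1}\dd y=\frac{\nu_1}{\alpha+2}\,\mathcal I(\alpha+2)\,B_0,$$
where
$$\mathcal I(b)=\int_{\R^3}\partial_s^{l+1}(s^2+|y|^2)^{b/2}\Big|_{s=1}\dd y=\pi^{3/2}\,\frac{\Gamma(-\frac{b+3}2)}{\Gamma(-\frac b2)}\prod_{i=0}^l(b+3-i).$$
The last formula is elementary for $b<-3$. It extends to $\operatorname{Re}b<l-2$ by analytic continuation. Now $b=\alpha+2\geq1$ is not an even integer. If $b$ is not an integer, no factor vanishes. If $b$ is odd, the simple zero of the product cancels the simple pole of the numerator. In both cases $\mathcal I(b)\neq0$.

The integral in \eqref{eq:kernel} equals $(\int_Gk_N):\ep(\rho_N)(x_N)+O(g_N(x_N))$. By \eqref{eq:point} and the choice of $B_0$, it stays bounded away from zero. This contradicts \eqref{eq:small}.
\end{proof}

\section{The approximated system}

We begin with a lower bound for stochastic Taylor polynomials. Put $\beta_0(t)=t$. For a word $\mathbf a=(a_1,\dots,a_n)\in\{0,\dots,m\}^n$ let $|\mathbf a|=n$ and
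$$I_{\mathbf a}(t)=\int_{0<s_1<\dots<s_n<t}\mathrm d\beta_{a_1}(s_1)\cdots\mathrm d\beta_{a_n}(s_n)$$
in the It\^o sense, with $I_\emptyset=1$.

\begin{lemma}\label{lem:anti}
Let $h\in(0,1]$, $M\in\N$ and $Y=\sum_{|\mathbf a|<M}c_{\mathbf a}I_{\mathbf a}$ with $c_{\mathbf a}\in\R$. For each word with $|\mathbf a|<M$ we have, with probability at least $\frac34$,
$$\|Y\|_{L^2(0,h)}\geq(CM)^{-M}\Big(\frac h{2M^3}\Big)^{|\mathbf a|+1}|c_{\mathbf a}| .$$
Here $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Write a word as $0^{\gamma_0}j_10^{\gamma_1}\cdots j_k0^{\gamma_k}$ with nonzero letters $\mathbf j=(j_1,\dots,j_k)$. Integrating out the time variables, with $s_0=0$ and $s_{k+1}=t$, gives
$$I_{\mathbf a}(t)=\int_{0<s_1<\dots<s_k<t}\ \prod_{i=0}^k\frac{(s_{i+1}-s_i)^{\gamma_i}}{\gamma_i!}\ \mathrm d\beta_{j_1}(s_1)\cdots\mathrm d\beta_{j_k}(s_k).$$
Let $q_{\mathbf j}(y)=\sum_\gamma c_{\mathbf a}\,y^\gamma/\gamma!$ for $y\in\R^{k+1}$, the sum being over the words with nonzero letters $\mathbf j$. Different $\mathbf j$ give orthogonal integrals. With $\ell=h/M$, It\^o's isometry yields
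$$\E\|Y\|_{L^2(0,h)}^2=\sum_{\mathbf j}\int_{y_i\geq0,\ \sum y_i\le h}q_{\mathbf j}^2\dd y\geq\sum_{\mathbf j}\|q_{\mathbf j}\|^2_{L^2([0,\ell]^{k+1})}.$$
A polynomial $q$ of degree less than $M$ on $[0,\ell]$ satisfies $\|q\|_\infty\le M\ell^{-1/2}\|q\|_{L^2}$ and Markov's inequality $\|q'\|_\infty\le2M^2\ell^{-1}\|q\|_\infty$. So $|q^{(i)}(0)|\le(2M^2/\ell)^{i+1}\|q\|_{L^2}$. Using this in each variable we find
$$|c_{\mathbf a}|=|\partial^\gamma q_{\mathbf j}(0)|\le(2M^3/h)^{|\mathbf a|+1}\big(\E\|Y\|^2_{L^2(0,h)}\big)^{1/2}.$$
By \cite[Theorem 8]{CW}, a polynomial $Z$ of degree at most $d$ in finitely many Gaussian variables satisfies $\p(|Z|<\theta\,\E|Z|)\le Cd\,\theta^{1/d}$, with an absolute constant. This passes to $L^2$-limits. So it applies to $Z=\|Y\|^2_{L^2(0,h)}$, which lies in the sum of the Wiener chaoses of order at most $2M$. Take $\theta=(8CM)^{-2M}$.
\end{proof}

For the rest of this section we fix $K$, $\delta=\delta_{2K}$ and $r\in(0,\delta]$. For small $\tau>0$ we put
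\begin{equation}\label{eq:parameters}
R=\tau^{-2},\qquad N=\tau^{-0.51},\qquad M=\lceil\tau^{-3/4}\rceil,\qquad\Lambda=R^{2M}.
\end{equation}
Let $\chi:E\to E$ be smooth and compactly supported, with $\|\chi\|\le\delta$ and $\chi(\xi)=\xi$ for $\|\xi\|\le\delta/2$. For $u_0\in\Oc^r_{2K}$ let $u^R$ solve \eqref{eq:galerkin} with $a=u_0$ and $w=\chi(W)$. This process is adapted and stays in $H_R\cap\Oc_{4K}$.

Let $\mathcal B(u)$ be the restriction of $\Pi_RF'(u)$ to $H_R$, and let $J_{s,t}$ be the propagator of $\dot z=\mathcal B(u^R)z$. We have $\|\mathcal B(u^R)\|\le CR^2$. By \eqref{eq:mono}, $\|J_{s,t}\|\le2$ for $s\le t\le\tau$ if $\tau$ is small.

\begin{lemma}\label{lem:obs}
If $\tau$ is small, then for every $u_0\in\Oc^r_{2K}$ the following holds with probability at least $\frac{15}{16}$. We have $\sup_{[0,\tau]}\|W\|\le\delta/4$, and for all $\varphi\in H_R$
\begin{equation}\label{eq:obs}
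\|J_{0,\tau}^*\varphi\|\le\frac1{16}\|\varphi\|+\Lambda\Big(\sum_j\int_0^\tau\langle J_{t,\tau}^*\varphi,\sigma_j\rangle^2\dd t\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Divide $[0,\tau]$ by points $t_i=ih$ into $I=\lceil\tau R^{22}\rceil$ intervals. Then $I\geq R^{21}$ and $\frac12R^{-22}\le h\le R^{-22}$.

\textbf{Step 1: one short interval.}
Fix a deterministic $\rho_0\in H_R\setminus\{0\}$ and solve
\begin{equation}\label{eq:adjoint}
\dot\rho=-\mathcal B(u^R)^*\rho,\qquad\rho(0)=\rho_0,
\end{equation}
forward in time. Then $\rho$ is adapted. Put $\lambda(t)=\|\nabla\ep(\rho(t))\|/\|\ep(\rho(t))\|$. We call the index $i$ \emph{active} if $\lambda(t_i)\le N$ and $\|W(t_i)\|\le\delta/4$. We call it \emph{successful} if
$$\sum_j\int_{t_i}^{t_{i+1}}\langle\rho,\sigma_j\rangle^2\dd t\geq\Lambda^{-1}\|\rho(t_i)\|^2 .$$
We claim that, given the past up to $t_i$, an active index is successful with probability at least $\frac12$.

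To prove this we move the origin of time to $t_i$ and normalize $\|\rho(t_i)\|=1$. Let $\vartheta$ be the first time at which the increment of $W$ has norm $\delta/4$. Up to time $h\wedge\vartheta$, the pair $Z=(u^R,\rho)$ is a diffusion in $\mathcal K=(H_R\cap\Oc_{4K})\times\{\|\rho\|\le2\}$. Its noise fields are the derivatives $\Lc_j$ with respect to $u$ in the directions $\sigma_j$, and its generator is
$$\Lc_0=\langle\Pi_RF(u)+f,\partial_u\rangle-\langle\mathcal B(u)^*\rho,\partial_\rho\rangle+\frac12\sum_{j=1}^m\Lc_j^2 .$$
Write $\Lc_{\mathbf a}=\Lc_{a_1}\cdots\Lc_{a_n}$ and $\phi_j(u,\rho)=\langle\rho,\sigma_j\rangle$. For nonzero letters $j_1,\dots,j_n$ we have
$$\Lc_{j_n}\cdots\Lc_{j_2}\Lc_0\phi_{j_1}=-\big\langle F^{(n)}(u)[\sigma_{j_1},\dots,\sigma_{j_n}],\rho\big\rangle .$$
Note that $\|\ep(\rho)\|\geq\frac12\|\rho\|$ and $N^{4/3}=\tau^{-0.68}$. So Proposition \ref{prop:brackets} gives an index $j$ and a word $\mathbf a^*$ with
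\begin{equation}\label{eq:word}
|\mathbf a^*|\le\tau^{-0.68},\qquad|\Lc_{\mathbf a^*}\phi_j(Z_0)|\geq\tfrac12\exp(-\tau^{-0.68}).
\end{equation}

On $H_R$ we have $\|\nabla z\|_\infty\le CR^{5/2}\|z\|$. Hence the coefficients of $\Lc_0$ are holomorphic and bounded by $CR^2$ on the complex ball of radius $R^{-3}$ around any point of $\mathcal K$. We apply Cauchy's estimates $M$ times, each time reducing the radius by $R^{-3}/M$. For $|\mathbf a|=M$ this gives $|\Lc_{\mathbf a}\phi_j|\le C(CR^6M^2)^M\le R^{9M}$ on $\mathcal K$.

Iterating It\^o's formula, we get for $t\le h\wedge\vartheta$
$$\phi_j(Z_t)=Y(t)+\mathcal R(t),\qquad Y=\sum_{|\mathbf a|<M}\Lc_{\mathbf a}\phi_j(Z_0)I_{\mathbf a}.$$
Here $\mathcal R$ is a sum of $(m+1)^M$ iterated integrals of order $M$, with integrands $\Lc_{\mathbf a}\phi_j(Z_{\cdot\wedge\vartheta})$. Therefore
$$\big(\E\,\mathcal R(t)^2\big)^{1/2}\le\big((m+1)R^9h^{1/2}\big)^M\le R^{-M},$$
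and $\|\mathcal R\|_{L^2(0,h)}\le R^{-M}$ outside an event of probability at most $h$. For small $\tau$ we have $CM\le R^{2/5}$ and $2M^3/h\le R^{24}$, and $\tau^{-0.68}=o(M)$. So Lemma \ref{lem:anti} and \eqref{eq:word} show that $\|Y\|_{L^2(0,h)}\geq R^{-M/2}$ with probability at least $\frac34$. Since $\p(\vartheta<h)\to0$, we conclude that $\|\phi_j(Z)\|_{L^2(0,h)}\geq R^{-M}$ with probability at least $\frac12$. This is the claim.

\textbf{Step 2: a net of initial values.}
Attach to each index the factor $1$ if it is not active, $0$ if it is active and successful, and $2$ otherwise. By Step 1 the product of these factors has expectation at most one. So the event
$$\mathcal E(\rho_0)=\{\text{at least $I/2$ indices are active, and none of them is successful}\}$$
has probability at most $2^{-I/2}$. Let $\mathcal N\subset H_R\setminus\{0\}$ be an $\exp(-R^3)$-net of the ball of radius $2$. As $\dim H_R\le CR^3$, we may take $|\mathcal N|\le\exp(CR^6)$. The probability of $\bigcup_{\rho_0\in\mathcal N}\mathcal E(\rho_0)$ thus tends to zero with $\tau$. So does the probability that $\sup_{[0,\tau]}\|W\|>\delta/4$.

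\textbf{Step 3: conclusion.}
Suppose that $\sup_{[0,\tau]}\|W\|\le\delta/4$ and that \eqref{eq:obs} fails for some $\varphi$ with $\|\varphi\|=1$. It remains to show that one of the events $\mathcal E(\rho_0)$ occurs.

The function $\tilde\rho(t)=J_{t,\tau}^*\varphi$ solves the differential equation in \eqref{eq:adjoint}. It satisfies $\frac1{32}\le\|\tilde\rho\|\le2$ and $\sum_j\int_0^\tau\langle\tilde\rho,\sigma_j\rangle^2\le4\Lambda^{-2}$. Choose $\rho_0\in\mathcal N$ closest to $\tilde\rho(0)$. Then $\|\rho-\tilde\rho\|\le\exp(CR^2-R^3)$, and so
$$\tfrac1{40}\le\|\rho\|\le3,\qquad\sum_j\int_0^\tau\langle\rho,\sigma_j\rangle^2\dd t\le9\Lambda^{-2}.$$
In particular no index is successful.

Test \eqref{eq:adjoint} with $-\Delta\rho$. As $S'(\ep(u^R))$ is uniformly positive and uniformly Lipschitz in $x$,
$$\frac{\mathrm d}{\mathrm dt}\|\nabla\rho\|^2=2\langle\rho,F'(u^R)\Delta\rho\rangle\geq c\|\nabla^2\rho\|^2-C\|\nabla\rho\|^2=(c\lambda^2-C)\|\nabla\rho\|^2 .$$
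Since $\frac1{40}\le\|\nabla\rho\|\le3R$, it follows that $\int_0^\tau\lambda^2\dd t\le C\log R$. Also $|\dot\lambda|\le CR^4$. Hence the mean of $\lambda(t_i)^2$ over $i$ is at most $C\tau^{-1}\log R\le N^2/2$. So at least half of the indices are active.
\end{proof}

For $u_0\in\Oc^r_K$ let $u$ be the regular solution driven by $W$, and put
$$Q_\tau\psi(u_0)=\E\Big[\psi(u(\tau));\ \sup_{[0,\tau]}\|W\|\le\delta/2\Big].$$

\begin{proposition}\label{prop:step}
Let $\tau$ be small, depending on $K$ and $r$, and let $\exp(\tau^{-4/5})\le b\le\exp(\tau^{-1})$. For every $2b$-Lipschitz function $\psi:H\to[0,1]$ there is a $b$-Lipschitz function $\tilde\psi:H\to[0,1]$ such that $|Q_\tau\psi-\tilde\psi|\le\tau$ on $\Oc^r_K$.
\end{proposition}

\begin{proof}
Let $u_0\in\Oc^r_{2K}$. We regard $X=u^R(\tau)$ as a function of $\Pi_Ru_0$ and of $\beta\in C([0,\tau];\R^m)$. The field $y=u^R-\chi(W)$ solves the ordinary differential equation $\dot y=\Pi_RF(y+\chi(W))$. Since $\|J_{s,t}\|\le2$, variation of constants shows that the first two Fr\'echet derivatives of $X$ are bounded by $R^C$, for every path $\beta$.

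Let $J=J_{0,\tau}$, and let $\A:L^2(0,\tau;\R^m)\to H_R$ be the Malliavin derivative of $X$. On the event of Lemma \ref{lem:obs} the cut-off is not active, so the square root in \eqref{eq:obs} equals $\|\A^*\varphi\|$. Let $e\in H_R$ with $\|e\|\le1$. Following \cite{HM1}, we put $\gamma=(16\Lambda)^{-2}$ and
$$\mathfrak h=\A^*(\A\A^*+\gamma)^{-1}Je,\qquad\varphi=Je-\A\mathfrak h=\gamma(\A\A^*+\gamma)^{-1}Je .$$
We always have $\|\varphi\|\le2$. On the event of Lemma \ref{lem:obs},
$$\|\varphi\|^2+\gamma^{-1}\|\A^*\varphi\|^2=\langle Je,\varphi\rangle\le\tfrac1{16}\big(\|\varphi\|+\gamma^{-1/2}\|\A^*\varphi\|\big),$$
which gives $\|\varphi\|\le\frac18$. Hence $\E\|\varphi\|\le\frac14$.

The map $\beta\mapsto\mathfrak h$ and its Fr\'echet derivative are bounded by $R^C\Lambda^4$. If $\Theta$ is a bounded operator from $C([0,\tau];\R^m)$ to a Hilbert space, its restriction to the Cameron--Martin space has squared Hilbert--Schmidt norm $\E\|\Theta\beta\|^2\le C\|\Theta\|^2$. So by \cite[Proposition 1.3.1]{Nu} the Skorokhod integral $\boldsymbol\delta(\mathfrak h)$ satisfies
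$$\E\,\boldsymbol\delta(\mathfrak h)^2\le\E\|\mathfrak h\|^2+\E\|D\mathfrak h\|_{\rm HS}^2\le(R^C\Lambda^4)^2 .$$
By \eqref{eq:parameters}, $R^C\Lambda^4\le b/2$ for small $\tau$. If $\psi$ is $C^1$ on $H_R$, integration by parts on Wiener space gives
$$|\partial_e\E\psi(X)|=\big|\E[\psi(X)\boldsymbol\delta(\mathfrak h)]+\E\langle\nabla\psi(X),\varphi\rangle\big|\le\frac b2+\frac{2b}4=b .$$
By \eqref{eq:interp}, two points of $\Oc_K^r$ at distance at most $1/b$ are joined by a segment in $\Oc^r_{2K}$. As $0\le\psi\le1$, it follows that $u_0\mapsto\E\psi(X)$ is $b$-Lipschitz on $\Oc_K^r$. By mollification on $H_R$ this holds for all $\psi$ as in the statement. Let $\tilde\psi:H\to[0,1]$ be a $b$-Lipschitz extension. By Lemma \ref{lem:local} b),
$$|Q_\tau\psi-\tilde\psi|\le Cb\,e^{-r/\tau^2}+\p\Big(\sup_{[0,\tau]}\|W\|>\delta/2\Big)\le\tau\qquad\text{on }\Oc^r_K$$
if $\tau$ is small.
\end{proof}

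\section{Long-time behaviour}

In this section we prove Theorems \ref{thm:feller} and \ref{thm:main}. The existence of Markov solutions is Proposition \ref{prop:markov} in the appendix. We fix one of them; no constant below depends on this choice.\\

\noindent\textbf{Step 1: continuity on $\Oc_K$}\\
We show that for all $K$ and $\eta,t_0>0$ there is $C_*$ such that
\begin{equation}\label{eq:localTV}
\|P_t(u_0,\cdot)-P_t(u_0',\cdot)\|_\TV\le6\eta+C_*\|u_0-u_0'\|\qquad\text{for }u_0,u_0'\in\Oc_K,\ t\geq t_0 .
\end{equation}
Let $\delta=\delta_{4K}$ and $\Omega_s=\{\sup_{[0,s]}\|W\|\le\delta/4\}$. Choose $t_1\le\min\{t_0,\delta\}$ with $\p(\Omega_{t_1})\geq1-\eta$. By \eqref{eq:CK} it suffices to prove \eqref{eq:localTV} with $t$ replaced by an arbitrary $s\in[t_1/2,t_1]$.

Put $r=t_1/4$ and $\tau_j=j^{-9/8}$. For large $j$ we have $\exp(\tau_j^{-4/5})\le2^j\le\exp(\tau_j^{-1})$. Fix $j_0$ such that Proposition \ref{prop:step}, with $2K$ in place of $K$, applies to $\tau=\tau_j$ and $b=2^j$ for all $j\geq j_0$, and such that $\sum_{j\geq j_0}\tau_j\le\min\{r,\eta\}$.

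Let $\psi:H\to[0,1]$ be Lipschitz. Choose $j_1>j_0$ such that $\psi_{j_1}:=\psi$ is $2^{j_1}$-Lipschitz. By downward induction we obtain $2^j$-Lipschitz functions $\psi_j:H\to[0,1]$ with $|Q_{\tau_j}\psi_{j+1}-\psi_j|\le\tau_j$ on $\Oc^r_{2K}$. Let $u$ be the regular solution starting at $u_0$, and put
$$s_j=s-\sum_{i=j}^{j_1-1}\tau_i\geq r,\qquad m_j(u_0)=\E\big[\psi_j(u(s_j));\Omega_{s_j}\big].$$
On $\Omega_{s_j}$ we have $u(s_j)\in\Oc_{2K}^r$. Consider the part of $\Omega_{s_j}$ on which $\|W-W(s_j)\|\le\delta/2$ throughout $[s_j,s_{j+1}]$. It contains $\Omega_{s_{j+1}}$. So the independence of the increments of $W$ gives
$$|m_{j+1}-m_j|\le\tau_j+\p(\Omega_{s_j}\setminus\Omega_{s_{j+1}}).$$
By Lemma \ref{lem:relative}, every martingale solution starting at $u_0$ equals $u$ on $[0,s]$ on the event $\Omega_s$. Summing over $j$ we get $|P_s\psi(u_0)-m_{j_0}(u_0)|\le3\eta$. On the other hand, $m_{j_0}$ is $C2^{j_0}$-Lipschitz on $\Oc_K$, and $j_0$ does not depend on $\psi$. The total variation distance is the supremum over Lipschitz functions with values in $[0,1]$, so \eqref{eq:localTV} follows.\\

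\noindent\textbf{Step 2: proof of Theorem \ref{thm:feller}}\\
Let $u_0\in\Oc_K$ and $\eta>0$. Choose $t_1\le\min\{t_0/2,\delta_{2K}\}$ such that the event $\Omega'=\{\sup_{[0,t_1]}\|W\|\le\delta_{2K}\}$ has probability at least $1-\eta$. Let $v_0$ be close to $u_0$ in $H$, and pick $s\in[t_1/2,t_1]$ outside $\mathcal T(v_0)\cup\mathcal T(u_0)$. Let $v$ be a martingale solution with law $\mathbf P_{v_0}$, and let $u$ be the regular solution starting at $u_0$ with the same noise.

By Proposition \ref{prop:smoothing} and Lemma \ref{lem:relative}, on $\Omega'$ we have $v(s),u(s)\in\Oc_{4K}$ and $\|v(s)-u(s)\|\le C\|v_0-u_0\|$. We use \eqref{eq:CK} and then \eqref{eq:localTV} with $4K$ and $t_0/2$. For Borel sets $B$ and $t\geq t_0$ this gives
$$\big|P_t(v_0,B)-\E[P_{t-s}(u(s),B);\Omega']\big|\le7\eta+CC_*\|v_0-u_0\| .$$
The same bound holds with $u_0$ in place of $v_0$, and the expectation is the same in both cases. As $\eta$ is arbitrary, Theorem \ref{thm:feller} follows.\\

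\noindent\textbf{Step 3: a Lyapunov function}\\
Let $V(v)=e^{\|v\|}$. We show that
\begin{equation}\label{eq:lyapunov}
P_tV\le\tfrac12V+C_0\qquad\text{for all }t\geq1 .
\end{equation}
Write $\|v\|^2=\|v-W\|^2+2\langle v-W,W\rangle+\|W\|^2$. We use \eqref{eq:energy} for the first term and It\^o's formula in $E$ for the other two. By \eqref{eq:growth} and the inequalities of Korn and Sobolev, the dissipation controls $\|v\|^{6/5}$ and absorbs the work of $f$. With $\mathcal M_t=2\sum_j\int_0^t\langle v,\sigma_j\rangle\dd\beta_j$ we obtain, almost surely and for all admissible $s\le t$,
\begin{equation}\label{eq:stochenergy}
\|v(t)\|^2+c\int_s^t\|v\|^{6/5}\le\|v(s)\|^2+\mathcal M_t-\mathcal M_s+C(t-s).
\end{equation}
Let $a=\max\{\|v_0\|,a_0\}$ with $a_0$ large, let $\mathcal M^*=\sup_{[0,3]}|\mathcal M|$, and let $t\in[1,3]$. If $\|v\|\geq a/2$ almost everywhere on $[0,t]$, we use \eqref{eq:stochenergy} with $s=0$. Otherwise we use it with an admissible $s$ at which $\|v(s)\|<a/2$. In both cases $\|v(t)\|^2\le a^2-2c_1a^{6/5}+2\mathcal M^*$ with some $c_1>0$. Hence
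$$\|v(t)\|\le a-c_1a^{1/5}+\mathcal M^*/a .$$
Let $y>0$. As long as $|\mathcal M|\le ya$, \eqref{eq:stochenergy} bounds the quadratic variation of $\mathcal M$ on $[0,3]$ by $C(a^2+ya)$. The exponential martingale inequality gives
$$\p(\mathcal M^*>ya)\le2\exp\Big(-\frac{y^2}{C(1+y/a)}\Big).$$
So $\E\exp(\mathcal M^*/a)$ is bounded uniformly for large $a$. If $a_0$ is large, $P_tV(v_0)\le\frac12e^a\le\frac12V(v_0)+\frac12e^{a_0}$ for $t\in[1,3]$. For $t>3$ we apply \eqref{eq:CK} with an intermediate time in $[t-2,t-1]\setminus\mathcal T(v_0)$. Induction gives \eqref{eq:lyapunov} with $C_0=e^{a_0}$.\\

\noindent\textbf{Step 4: overlap of the transition probabilities}\\
The field $\zeta=(\cos x_3,\sin x_3,0)$ belongs to $E$ and has constant positive shear rate. By Theorem \ref{thm:feller} there is $e>0$ such that
\begin{equation}\label{eq:ball}
\|P_t(v_1,\cdot)-P_t(\zeta,\cdot)\|_\TV\le\tfrac14\qquad\text{if }\|v_1-\zeta\|\le e,\ t\geq1 .
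\end{equation}
Let $v$ be a Leray solution with $V(v(0))\le8C_0$. Suppose that for some $s>0$ and some $\theta\le\min\{1,e/4\}$ its driving path satisfies
\begin{equation}\label{eq:path}
\sup_{[0,s]}\|w\|<\|\zeta\|+1,\qquad\int_0^s\|w\|\dd t<\theta,\qquad\|w(s)-\zeta\|<\theta .
\end{equation}
By Gronwall's lemma, the right-hand side of \eqref{eq:apriori} is at most $C\theta$ on subintervals of $[0,s]$, and $\int_0^s\int_G\Sigma:\ep(v)\le C$. The constants do not depend on $s$ or $\theta$.

Whenever $\|v\|\geq e/4$ we have $\|\ep(v)\|_{L^p}\geq ce$. Then $\int_G\Sigma:\ep(v)\geq c(e)>0$ by (S1) and (S2). The set of times at which $\|w\|\geq e/4$ has measure at most one. So there is $T_0$ such that, if $s\geq T_0$, we have $\|v-w\|\le e/2$ at some admissible time before $s$. Then $\|v(s)-w(s)\|^2\le e^2/4+C\theta$. Fixing $\theta$ small enough, we get $\|v(s)-\zeta\|\le e$.

The process $W$ is a non-degenerate Brownian motion with drift in $E$. Hence the probability that it satisfies \eqref{eq:path} is positive. This probability is lower semicontinuous in $s$, so it is at least some $c_0>0$ for $s\in[T_0,T_0+1]$. Put $T=T_0+2$. From \eqref{eq:CK} and \eqref{eq:ball} we conclude that
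\begin{equation}\label{eq:overlap}
\|P_t(v_0,\cdot)-P_t(v_0',\cdot)\|_\TV\le1-\tfrac{c_0}2\qquad\text{if }V(v_0)+V(v_0')\le8C_0,\ t\geq T .
\end{equation}

\noindent\textbf{Step 5: proof of Theorem \ref{thm:main}}\\
We follow the proof of Harris' theorem in \cite{HM4}, taking care of the exceptional times. Put $\gamma=c_0/(4C_0)$ and $\|\mu\|_*=\int(1+\gamma V)\dd|\mu|$. For $t\geq T$, \eqref{eq:lyapunov} gives
$$\|P_t(v_0,\cdot)-P_t(v_0',\cdot)\|_*\le2\|P_t(v_0,\cdot)-P_t(v_0',\cdot)\|_\TV+\tfrac\gamma2\big(V(v_0)+V(v_0')\big)+2\gamma C_0 .$$
If $V(v_0)+V(v_0')\le8C_0$ we use \eqref{eq:overlap}. Otherwise we use $2C_0\le\frac14(V(v_0)+V(v_0'))$. In both cases the right-hand side is at most $q\,(2+\gamma V(v_0)+\gamma V(v_0'))$, with a fixed $q<1$. Integrating against the product of the positive and negative parts of $\mu_1-\mu_2$, we get
$$\|(\mu_1-\mu_2)P_t\|_*\le q\|\mu_1-\mu_2\|_*\qquad(t\geq T)$$
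for all probability measures $\mu_1,\mu_2$ which integrate $V$.

Given $t\geq T$, divide $[0,t]$ into intervals with lengths in $[T,3T]$, using interior points outside $\mathcal T(v_0)\cup\mathcal T(v_0')$. By \eqref{eq:CK},
\begin{equation}\label{eq:contraction}
\|P_t(v_0,\cdot)-P_t(v_0',\cdot)\|_\TV\le Ce^{-ct}\big(V(v_0)+V(v_0')\big).
\end{equation}
Integrate this against $P_s(v_0,\mathrm dv_0')$. By \eqref{eq:CK} and \eqref{eq:lyapunov},
$$\|P_t(v_0,\cdot)-P_{t+s}(v_0,\cdot)\|_\TV\le Ce^{-ct}V(v_0)\qquad\text{for almost every }s\geq1 .$$
Any two large times can thus be compared with a common later time. So $P_t(v_0,\cdot)$ converges in total variation, at the stated rate. By \eqref{eq:contraction} the limit $\mu$ does not depend on $v_0$. Letting $s\to\infty$ in \eqref{eq:CK} shows that $\mu$ is invariant. If $\mu'$ is invariant, then $\mu'=\mu'P_t\to\mu$ by dominated convergence. This completes the proof.\qed

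\section{Appendix: existence of Markov solutions}

We need the following consequence of the solenoidal Lipschitz truncation of Breit, Diening and Schwarzacher \cite[Theorem 2.16 and Corollary 2.17]{BDS}.

\begin{lemma}\label{lem:BDS}
Let $Q_0\subset\R\times\R^3$ be a cylinder, $p>\frac65$ and $1<\sigma<\min\{p,p'\}$. Let the solenoidal fields $z_n$ be bounded in $L^\infty(L^\sigma)$ and tend to zero weakly in $L^p(W^{1,p})$ and strongly in $L^\sigma(Q_0)$. Suppose that $\partial_tz_n=\Div(G_n+G_n')$ against solenoidal test fields, where $G_n\rightharpoonup0$ in $L^{p'}(Q_0)$ and $G_n'\to0$ in $L^\sigma(Q_0)$. Let $\phi\in C_0^\infty(\frac16Q_0)$ with $\mathbf 1_{\frac18Q_0}\le\phi\le1$. Then for all large $k$ there are sets $O_{n,k}$ with $\limsup_n|O_{n,k}|\le C2^{-k}$ such that, for every $\Xi\in L^{p'}(Q_0)$,
$$\limsup_{n\to\infty}\Big|\int_{Q_0\setminus O_{n,k}}\phi\,(G_n+\Xi):\nabla z_n\Big|\le C2^{-k/p}.$$
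\end{lemma}

The \emph{$n$-th regularized problem} is obtained from Definition \ref{def:leray} by replacing $\Sigma$ and $v\otimes v$ with
$$S_n(\ep(v))=\min\{1,n|\ep(v)|\}\,S(\ep(v)),\qquad\min\{1,n\|v\|^{-2}\}\,\varrho_n*\big((\varrho_n*v)\otimes(\varrho_n*v)\big).$$
Here $\varrho_n$ is an even mollifier in space.

\begin{lemma}\label{lem:stability}
Let $v_n$ be Leray solutions, or solutions of the $n$-th regularized problem, driven by $w_n$. Suppose that $v_n(0)\to v_0$ in $H$ and $w_n\to w$ locally uniformly. Then a subsequence of $(v_n)$ converges in $C([0,\infty);H^{-3})$ to a Leray solution $v$ driven by $w$, with $v(0)=v_0$.
\end{lemma}

\begin{proof}
We work on bounded time intervals. Estimate \eqref{eq:apriori} holds in both cases. So $v_n$ is bounded in $L^\infty(H)\cap L^p(W^{1,p})$, and the stresses $\Sigma_n$ are bounded in $L^{p'}$. Therefore $\partial_t(v_n-w_n)$ is bounded in $L^{p'}(H^{-3})$. Since $p>\frac65$, the Aubin--Lions lemma and interpolation give a subsequence such that $v_n\to v$ in $C(H^{-3})$, in $L^{2\sigma}$ of space-time for some $\sigma>1$, and in $H$ at almost every time. Thus the convective terms converge to $v\otimes v$ in $L^\sigma$. We may assume that $\Sigma_n\rightharpoonup\Sigma$ in $L^{p'}$. Then $v$ and $\Sigma$ satisfy Definition \ref{def:leray} (a).

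Apply Lemma \ref{lem:BDS}, with $\sigma$ close to $1$, to
$$z_n=(v_n-w_n)-(v-w),\qquad G_n=\Sigma_n-\Sigma,\qquad\Xi=\Sigma-S(\ep(v)).$$
Let $\tilde\Sigma_n=S(\ep(v))$ for Leray solutions, and $\tilde\Sigma_n=S_n(\ep(v))$ for the regularized problem. Then $\tilde\Sigma_n\to S(\ep(v))$ in $L^{p'}$, and $\nabla(w_n-w)\to0$ uniformly. So the nonnegative functions $(\Sigma_n-\tilde\Sigma_n):\ep(v_n-v)$ tend to zero locally in measure. By strict monotonicity, $\ep(v_n)\to\ep(v)$ almost everywhere along a subsequence. Hence $\Sigma=S(\ep(v))$ where $\ep(v)\ne0$, and $|\Sigma|\le\limsup_n|\Sigma_n|\le g$ elsewhere.

Finally, \eqref{eq:energy} passes to the limit for $s=0$ and for almost every $s$, by Fatou's lemma and the weak lower semicontinuity of the norm.
\end{proof}

\begin{proposition}\label{prop:markov}
Under {\rm(S1)}, {\rm(S2)} and {\rm(N)} there is a Markov solution.
\end{proposition}

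\begin{proof}
Let $\mathcal C'(v_0)$ be the set of joint laws of $(v,W)$ for martingale solutions starting at $v_0$, and let $\mathcal C(v_0)$ be the set of their first marginals. A law belongs to $\mathcal C'(v_0)$ if and only if
\begin{itemize}
\item it is concentrated on pairs $(v,w)$ such that $v$ is a Leray solution driven by $w$ with $v(0)=v_0$;
\item for every $t$, the conditional law of $w(t+\cdot)-w(t)$ given $(v,w)|_{[0,t]}$ is the law of $W$.
\end{itemize}
By Lemma \ref{lem:stability}, the triples $(v_0,v,w)$ in the first condition form a closed set. Both conditions are preserved under mixtures.

We use the selection theorem \cite[Theorem 2.8]{FR}. It provides a Borel selection with property (b) of Definition \ref{def:markov} from any Borel family of non-empty compact convex sets $\mathcal C(v_0)$ of laws of weakly continuous paths, provided the following holds. For each $\mathbf P\in\mathcal C(v_0)$ and almost every $t$:
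\begin{enumerate}
\item[(i)] the conditional law of $v(t+\cdot)$ given $v|_{[0,t]}$ lies in $\mathcal C(v(t))$ almost surely;
\item[(ii)] if $\mathbf P$ is continued after time $t$ by laws in $\mathcal C(v(t))$ which depend measurably on $v|_{[0,t]}$, then the result lies in $\mathcal C(v_0)$.
\end{enumerate}

\emph{Compactness and measurability.} Let $v_0^n\to v_0$ in $H$ and $\mathbf P_n'\in\mathcal C'(v_0^n)$. By the pathwise bounds in the proof of Lemma \ref{lem:stability}, the sequence $(\mathbf P_n')$ is tight. By Skorokhod's representation theorem and Lemma \ref{lem:stability}, each limit point satisfies the first condition above. The second one is stable under weak convergence. So the sets $\mathcal C'(v_0)$ and $\mathcal C(v_0)$ are compact, and they are Borel in $v_0$ by \cite[Lemma 12.1.8]{SV}.

\emph{Non-emptiness.} In the regularized problem, the viscous operator is monotone, hemicontinuous and coercive on $W^{1,p}\cap H\subset H$, with growth of order $p-1$. The convective operator is bounded and Lipschitz on $H$, and orthogonal to $v$. By \cite[Theorems 4.2.4 and 4.2.5]{PR} there is an adapted solution, and It\^o's formula holds for $\|v\|^2$. Equivalently, the regularized form of \eqref{eq:energy} holds with equality. The compactness argument just given then produces an element of $\mathcal C'(v_0)$.

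\emph{Property} (i). Let $\mathbf P'\in\mathcal C'(v_0)$ have first marginal $\mathbf P$. By Fubini's theorem, for almost every $t$ the path $v(t+\cdot)$ is almost surely a Leray solution driven by $w(t+\cdot)-w(t)$. For such $t$, the conditional law of this shifted pair given $(v,w)|_{[0,t]}$ lies in $\mathcal C'(v(t))$. The conditional law given $v|_{[0,t]}$ alone is a mixture of these.

\emph{Property} (ii). By the compactness above and the measurable selection theorem \cite[Section 12.1]{SV}, elements of $\mathcal C(v_1)$ can be lifted to $\mathcal C'(v_1)$ in a Borel way, jointly in $v_1$ and in the law. Continue $\mathbf P'$ after time $t$ by the lifted laws, adding the new driving path to $w(t)$. The condition on the increments of $w$ is preserved. The concatenated paths are Leray solutions, because \eqref{eq:energy} holds up to every final time for the first piece and from the initial time for the second.
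\end{proof}

\end{document}
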